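# Intersection Searching among Curved Objects: Exponents That Depend Only on the Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Afshani and Cheng [4] showed that, for very small query time, the space needed for intersection reporting among flat objects is governed by the number of parameters of a query. For general curved objects in three or more dimensions, the known upper bounds deteriorate with the number of parameters along the entire trade-off curve.

We show that this deterioration is not inherent. Any $n$ semialgebraic sets of constant complexity in $\mathbb R^d$ can be stored in $O(n^{2-1/d+\varepsilon})$ space so that the sets meeting a query set of the same kind can be counted in $O(n^{1-1/d+\varepsilon})$ time. Shapes and degrees affect only the constant factors. For polytopes of constant size we reach the optimal trade-off curve of simplex range searching, in every dimension.

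More generally, we assign to every semialgebraic predicate an integer $\rho$, its *rank*, which is at most $d$ for intersection in $\mathbb R^d$. Answering $n$ queries on $n$ inputs costs $O(n^{2-1/\rho+\varepsilon})$. Conversely, for every predicate of rank $\rho$, the two-sided version of the problem costs at least $n^{2-2/(\rho+1)-o(1)}$ in the pointer machine model.

## 1 Introduction

Consider $n$ objects in $\mathbb R^d$, such as ellipsoids, tori or spline patches. How quickly can we find those that meet a query object? The standard approach represents an object by its $t$ real parameters and searches in $\mathbb R^t$. As the objects become more complicated, its performance approaches that of brute force, although they still live in $\mathbb R^d$. We show that the ambient dimension alone guarantees a polynomial saving.

### 1.1 Background and Previous Results

We write $S(n)$ and $Q(n)$ for space and query time. Reporting $k$ objects takes $O(k)$ additional time. We call $S(n)+nQ(n)$ the *balanced cost*. The notation $O^*$ hides a factor $n^\varepsilon$, for any fixed $\varepsilon>0$.

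Simplex range searching in $\mathbb R^d$ has the trade-off $S(n)Q(n)^d=O^*(n^d)$ [23], which is essentially tight [2, 15]. Its balanced cost is $O^*(n^{2-2/(d+1)})$. For semialgebraic inputs and queries with $t$ parameters each, polynomial partitioning gives the same bounds with $t$ in place of $d$ [5, 6].

Ezra and Sharir [18] beat this parametric bound for segments and triangles in $\mathbb R^3$, obtaining balanced cost $O^*(n^{3/2})$. In $\mathbb R^4$ they obtained $O^*(n^{13/8})$ for segments and tetrahedra, and left open whether the parametric bound $O^*(n^{12/7})$ for triangles can be improved [19].

Exponents independent of the shapes are known in two settings. Agarwal, Aronov, Ezra, Katz and Sharir [5] treat arcs and *flat* regions in $\mathbb R^3$. For example, they answer arc queries among flat regions with $O^*(n^{4/3})$ space and $O^*(n^{2/3})$ time. They also handle segment queries among spherical caps. Chan, Cheng and Zheng [12] count intersection points of algebraic arcs in the *plane* with $O^*(n^{3/2})$ space and $O^*(n^{1/2})$ time. For general objects in dimension $d\ge3$, we know of no earlier bound on the balanced cost with a shape-independent exponent below $2$.

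The lower bounds of Afshani and Cheng [3, 4] show that the number of parameters does matter when $Q(n)=n^{o(1)}$.

### 1.2 Our Results

For arbitrary semialgebraic inputs and queries of constant complexity in $\mathbb R^d$, we obtain (Theorem 11)
$$S(n)=O^*(n^{2-1/d}),\qquad Q(n)=O^*(n^{1-1/d}).$$
The structure counts or reports the objects that the query meets, and is built in $O^*(n^{2-1/d})$ expected time. The objects need not be flat, convex, connected, closed or in general position. For instance, the intersecting pairs among $n$ such objects in $\mathbb R^3$ can be counted in $O^*(n^{5/3})$ time. The parametric method gives $O^*(n^{9/5})$ already for ellipsoids.

For polytopes of constant size, the balanced cost drops to the optimal $O^*(n^{2-2/(d+1)})$ (Theorem 12). This improves both four-dimensional bounds above to $O^*(n^{8/5})$.

The first result is a case of a theorem about all semialgebraic predicates. Let a predicate have rank $\rho$ (Definition 2). Consider the problem of reporting the inputs on which two given queries disagree, which generalizes slab reporting. Its optimal balanced cost in the pointer machine model lies between
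$$n^{2-\frac{2}{\rho+1}-o(1)}\qquad\text{and}\qquad O^*\big(n^{2-\frac1\rho}\big)$$
(Theorems 10 and 15). Thus the rank determines the saving in the exponent to within a factor of two. We do not close this gap for curved objects.

### 1.3 Technical Contributions

The answer for a query $x$ and an input $y$ changes when the pair $(x,y)$ crosses a hypersurface, which we call the *wall*. We map the wall to $\mathbb R^{2\rho-1}$ so that each query and each input sweeps out a set of dimension at most $\rho-1$. A polynomial partition of that space covers the wall by a few small product sets. We recurse inside these products, and connectivity determines the answer outside them. This needs no secondary structures for "wide" objects or for the zero set of the partition, in contrast to [5, 18, 19]. A routing rule ensures that each object is counted once.

Several ideas come from earlier work. For plane curves, our map corresponds to the lift by slopes of Ellenberg, Solymosi and Zahl [17] and Sharir and Zahl [25]. The recursion is in the spirit of Aronov and Sharir [7]. Connectivity arguments and cylindrical decompositions appear in [5, 18], and partitioning from a sample is from [6]. The form that defines the rank underlies the rotational curvature of Phong and Stein [24], and Abelson [1] used ranks of mixed Hessians to bound communication. Section 3 adapts the classical theory of a Pfaffian equation [11]. The lower bound combines the counting method of [2, 14, 15] with an averaging of Jacobians familiar from harmonic analysis [20].

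## 2 Preliminaries

### 2.1 Models of Computation

Our algorithms run on the real RAM, and their reporting versions only follow pointers. For lower bounds we use the pointer machine model [14]. A structure is a rooted directed graph of out-degree at most two, with at most one input stored at each node. A query explores nodes by following edges from the root, and must reach a copy of every output. Space is the number of nodes, and query time is the number of explored nodes.

### 2.2 Semialgebraic Sets

A set has *constant complexity* if it is a Boolean combination of $O(1)$ polynomial inequalities of degree $O(1)$. A *family* is the collection of fibers of one semialgebraic set. We use the following standard facts [9, 10].

1. First-order definable sets are semialgebraic. For nonempty $E$ we have $\dim(\overline E\setminus E)<\dim E$, so boundaries are nowhere dense.
2. One can choose a point semialgebraically from every nonempty member of a family. A semialgebraic map on a semialgebraic analytic manifold is analytic, with locally constant rank, on a dense open semialgebraic subset.
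3. A family has finite VC-dimension. The connected components of its members form finitely many families. Each member lies in the zero set of a polynomial of bounded degree, where the zero set has the same dimension as the member.
4. (Cylindrical decomposition.) Given $m$ members of fixed families in $\mathbb R^t$, there is a partition of $\mathbb R^t$ into $m^{O(1)}$ connected cells, each inside or disjoint from each member. The cell of a point is identified by $m^{O(1)}$ questions. Each question is one of finitely many first-order formulas in the point and the parameters of $O(1)$ members.

Write $Z(f)$ for the zero set of $f$. The *cells of $f$* are the connected components of its complement. The first part of the next theorem is due to Guth [21], in the form given in [6]. The second is due to Barone and Basu [8].

**Theorem 1.** Consider semialgebraic sets of bounded complexity in $\mathbb R^e$, and let $D\ge1$.

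(a) For any multiset of $h$ such sets of dimension at most $q<e$, there is a nonzero polynomial of degree at most $D$ each of whose cells meets $O(h/D^{e-q})$ of the sets.

(b) Such a set of dimension at most $p$ meets $O(D^p)$ cells of any nonzero polynomial of degree at most $D$. In particular, there are $O(D^e)$ cells.

### 2.3 Predicates, Walls and Rank

A *predicate* is a fixed semialgebraic set $\Pi\subseteq\mathbb R^s\times\mathbb R^t$. The input is a set $Y\subset\mathbb R^t$ of $n$ points. A query $x\in\mathbb R^s$ asks for the $y\in Y$ with $(x,y)\in\Pi$. A pair in the boundary $\partial\Pi$ is a *tie*.

The closed sets $\overline{\operatorname{int}\Pi}$ and $\overline{\operatorname{int}\Pi^c}$ cover $\mathbb R^{s+t}$. Their intersection $W\subseteq\partial\Pi$ is the *wall*. A pair outside $W$ lies in exactly one of the two sets, and this defines its *generic value*, true or false. The generic value is locally constant outside $W$, and it agrees with $\Pi$ except at ties. A semialgebraic set of codimension two cannot disconnect a ball, so $W$ has dimension $s+t-1$ near each of its points.

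Let $\phi$ be a nonzero square-free polynomial vanishing on $\partial\Pi$, with partial gradients $\phi_x$ and $\phi_y$. Call $w\in W$ *smooth* if $\nabla\phi(w)\ne0$ and $Z(\phi)=W$ near $w$. The other points of $W$ form a set of dimension at most $s+t-2$, so smooth points are dense in $W$. Near a smooth point, one of $\{\phi>0\}$ and $\{\phi<0\}$ lies inside $\Pi$ and the other lies outside.

A smooth point is *regular* if $\phi_x\neq0$ and $\phi_y\ne0$. Let $W^*$ be the set of regular points. The remaining smooth points are critical for the projection to $\mathbb R^s$ or to $\mathbb R^t$. By Sard's theorem there are closed, nowhere dense semialgebraic sets $X_0,Y_0$ with
$$W\subseteq\overline{W^*}\cup(X_0\times\mathbb R^t)\cup(\mathbb R^s\times Y_0).\tag{1}$$

**Definition 2.** For $w\in W^*$, let $\beta_w$ be the bilinear form
$$\beta_w(u,v)=\sum_{i,j}\frac{\partial^2\phi}{\partial x_i\partial y_j}(w)\,u_iv_j,\qquad u\in\phi_x^\perp,\ v\in\phi_y^\perp .$$
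The *rank* of $\Pi$ is $\rho=1+\max_{w\in W^*}\operatorname{rank}\beta_w$. It is $1$ if $W^*$ is empty.

Changing the local equation of $W$ only rescales $\beta_w$, so the rank is well defined. Orthogonal range searching has rank $1$. The halfspace predicate $\langle x,y\rangle\le1$ in $\mathbb R^d$ has rank $d$.

## 3 Two Differential Geometry Lemmas

Let $\lambda$ be the restriction to $W^*$ of the $1$-form $\sum_i\phi_{x_i}dx_i$. The tangent space of $W^*$ is $\{(u,v):\phi_x\cdot u+\phi_y\cdot v=0\}$, and the kernel of $\lambda$ is its hyperplane $H=\phi_x^\perp\times\phi_y^\perp$. The terms of $d\lambda$ with two $x$-derivatives cancel, so on $H$ we have
$$d\lambda\big((u,v),(u',v')\big)=\beta_w(u',v)-\beta_w(u,v').\tag{2}$$
In particular, the rank of $d\lambda|_H$ is twice that of $\beta_w$.

**Lemma 3.** Let $F_x$ and $G_y$ be two families of subsets of $\mathbb R^d$. If $\Pi=\{(x,y):F_x\cap G_y\ne\emptyset\}$ is closed, then its rank is at most $d$.

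*Proof.* We may assume $W^*\neq\emptyset$. Since $W\subseteq\Pi$, we can choose $c(x,y)\in F_x\cap G_y$ semialgebraically for $(x,y)\in W$. The points where $\beta_w$ has rank $\rho-1$ form an open subset of $W^*$. Work near one of them at which $c$ is analytic with locally constant rank. Choose the sign of $\phi$ so that locally $\Pi\subseteq\{\phi\ge0\}$.

A level set $L$ of $c$ is a submanifold of codimension at most $d$ in $W^*$. If $(x,y)$ and $(x',y')$ lie in $L$, then $F_{x'}$ and $G_y$ share a point, so $\phi(x',y)\ge0$. Hence the function $(x',y')\mapsto\phi(x',y)$ on $L$ has a minimum at $(x,y)$. Its differential there is the restriction of $\lambda$ to $L$. Thus $\lambda$ vanishes on $L$, and so does $d\lambda$.

The tangent space of $L$ is therefore an isotropic subspace of $H$ for a form of rank $2(\rho-1)$. It has codimension at least $\rho-1$ in $H$, and so at least $\rho$ in the tangent space of $W^*$. Hence $\rho\le d$. ∎

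**Definition 4.** A *witness of type $(e,p,q)$*, where $q<e$, on a set $M\subseteq\mathbb R^s\times\mathbb R^t$ is an open semialgebraic map $z:M\to\mathbb R^e$ such that all the sets
$$Z_x=\{z(x,y'):(x,y')\in M\},\qquad Z^y=\{z(x',y):(x',y)\in M\}$$
satisfy $\dim Z_x\le p$ and $\dim Z^y\le q$.

For two smooth bodies that touch, one may think of $z$ as the point of contact together with the common tangent hyperplane. The next lemma constructs such a map for every predicate.

**Lemma 5.** If $\Pi$ has rank $\rho$, then a dense subset of $W^*$ is a finite union of semialgebraic sets, each having a witness of type $(2j-1,j-1,j-1)$ for some $j\le\rho$.

*Proof.* Let $M$ be the interior in $W^*$ of the set where $\beta_w$ has rank $j-1$. These sets, for $1\le j\le\rho$, have dense union, so it suffices to treat one of them. Let $K_1\subseteq\phi_x^\perp$ and $K_2\subseteq\phi_y^\perp$ be the left and right kernels of $\beta_w$. They have dimensions $s-j$ and $t-j$. By (2), $K=K_1\times K_2$ is the kernel of $d\lambda|_H$.

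*The distribution $K$ is integrable.* For vector fields $P,P'$ in $H$ we have $d\lambda(P,P')=-\lambda([P,P'])$. So $P$ lies in $K$ exactly when it lies in $H$ and $[P,H]\subseteq H$. By the Jacobi identity, such fields are closed under brackets. By Frobenius' theorem, $M$ is foliated by analytic leaves tangent to $K$, of dimension $s+t-2j$.

*The leaves are locally semialgebraic.* Consider the map $(x,y)\mapsto(x,[\phi_x])$ on $M$, where brackets denote a projective point. A tangent vector $(u,v)$ is in the kernel of its differential exactly when $u=0$ and $\phi_{xy}v$ is a multiple of $\phi_x$. This kernel is $0\times K_2$. So the fiber through $w=(x,y)$ is $\{x\}\times B_w$, where $B_w$ is a manifold of dimension $t-j$. Symmetrically, the fiber of $(x,y)\mapsto(y,[\phi_y])$ is $A_w\times\{y\}$, where $A_w$ has dimension $s-j$. The sets $A_w\times B_w$ form a family.

The two projections of the leaf through $w$ have constant ranks $s-j$ and $t-j$, which add up to its dimension. Near $w$ the leaf is therefore a product $A'\times B'$ of manifolds of these dimensions. The slice $\{x\}\times B'$ is tangent to $0\times K_2$, so $B'$ coincides with $B_w$ near $y$. Likewise $A'$ coincides with $A_w$ near $x$. Thus the local leaf coincides with $A_w\times B_w$ near $w$.

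*The leaves have semialgebraic labels.* Choose $\Delta$ so that each $A_w\times B_w$ lies in an $(s+t-2j)$-dimensional zero set of a polynomial of degree at most $\Delta$. Let $I(w)$ be the vector space of polynomials of degree at most $\Delta$ that vanish on $A_w\times B_w$ near $w$. Let $\zeta(w)$ be the matrix of the orthogonal projection onto $I(w)$. The map $\zeta$ is first-order definable, hence semialgebraic.

By analyticity, $\zeta$ is constant along leaves. Its level set through $w$ consists of common zeros of $I(w)$, so it has dimension at most $s+t-2j$. On the dense open set where $\zeta$ is analytic with locally constant rank, these two facts give $\ker d\zeta=K$. There $d\zeta$ has rank $(s+t-1)-(s+t-2j)=2j-1$.

For each choice of $2j-1$ entries of $\zeta$, let $z$ be the map they form, restricted to the open subset where their differentials are independent. It is a submersion with kernel $K$, so it is open. Fixing $x$ gives a manifold of dimension $t-1$ on which $dz$ has kernel $0\times K_2$, and hence rank $j-1$. Thus $\dim Z_x\le j-1$, and symmetrically $\dim Z^y\le j-1$. ∎

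## 4 Data Structures for Intersection Searching

Our algorithms inspect coordinates only through *local tests*. A local test finds the sign of a polynomial, from a fixed finite list, at the coordinates of the query and $O(1)$ inputs. By quantifier elimination, any fixed first-order question about $O(1)$ objects takes $O(1)$ local tests.

Until Section 4.3, the inputs and the query are *generic*: their coordinates are algebraically independent over the field generated by the coefficients of our formulas. Then there are no ties. Moreover, a nowhere dense set defined from a tuple $\omega$ of inputs contains neither the query nor any input outside $\omega$.

### 4.1 Covering the Wall

**Definition 6.** A predicate has *$(\theta,\sigma)$-covers* if there is a constant $C$ with the following property. For every $r\ge1$ there are an integer $h$ and at most $Cr^\sigma$ pairs of families $A_i(\omega)\subseteq\mathbb R^s$ and $B_i(\omega)\subseteq\mathbb R^t$, indexed by $\omega\in(\mathbb R^t)^h$. Given a nonempty generic $Y$, one can find in $O_r(|Y|)$ expected time a tuple $\omega\in Y^h$ such that for every generic query $x$:

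- **(C1)** every pair $(x,y)\in W$, with $y\in\mathbb R^t$, lies in some $A_i(\omega)\times B_i(\omega)$;
- **(C2)** $x$ lies in at most $Cr^\theta$ of the sets $A_i(\omega)$;
- **(C3)** each $B_i(\omega)$ contains at most $|Y|/r+h$ points of $Y$.

The complexity of the sets may depend on $r$, but $C$ may not.

**Lemma 7.** Let $M_1,\dots,M_m\subseteq W$ be sets whose closures cover $W^*$. Suppose that each has a witness whose type $(e,p,q)$ satisfies $p/(e-q)\le\theta$ and $e/(e-q)\le\sigma$. Then $\Pi$ has $(\theta,\sigma)$-covers.

*Proof.* Consider one of the sets, $M$, with witness $z$. Let $D=\lceil C_1r^{1/(e-q)}\rceil$ for a large constant $C_1$. For every $\omega=(y_1,\dots,y_h)$, Theorem 1(a) gives a polynomial $f$ of degree at most $D$ each of whose cells meets $Z^{y_i}$ for at most $h/(2r)$ indices $i$. By Facts 2 and 3, we can choose $f$ and list its cells semialgebraically in $\omega$. For each cell $\tau$ put
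$$A_\tau=\{x:Z_x\cap\tau\ne\emptyset\},\qquad B_\tau=\{y:Z^y\cap\tau\ne\emptyset\}.$$
The cover consists of the pairs $(\overline{A_\tau},\overline{B_\tau})$ for all $m$ sets $M$, together with $(\mathbb R^s,Y_0)$. Each $M$ contributes $O(D^e)=O(r^\sigma)$ pairs.

Since $z$ is open, the points $w\in M$ with $f(z(w))\ne0$ are dense in $M$. Each of them lies in some $A_\tau\times B_\tau$. Hence the products $\overline{A_\tau}\times\overline{B_\tau}$ cover $\overline M$. A generic query is not in $X_0$, so (1) gives (C1).

A generic query in $\overline{A_\tau}$ lies in $A_\tau$. By Theorem 1(b), this happens for $O(D^p)=O(r^\theta)$ cells, which gives (C2).

The sets $B_\tau$, over all cells of all polynomials of degree at most $D$, have finite VC-dimension. Draw $\omega$ uniformly from $Y^h$, with $h$ large in terms of $r$. By the Vapnik–Chervonenkis theorem [26], with probability at least $1/2$, the fractions of $\omega$ and of $Y$ in every such set differ by at most $1/(2r)$. In that case $|B_\tau\cap Y|\le|Y|/r$. Taking closures adds only points of $\omega$, and $Y_0$ contains no input. We test (C3) directly and resample until it holds. ∎

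**Lemma 8.** The pairs $(\theta,\sigma)$ for which a predicate has covers form a convex set. A Boolean combination of predicates with $(\theta,\sigma)$-covers has $(\theta,\sigma)$-covers.

*Proof.* Given two kinds of covers and $\gamma\in[0,1]$, apply the first with parameter $r^\gamma$ to get pairs $(A_i,B_i)$. Apply the second with parameter $r^{1-\gamma}$ to each $Y\cap B_i$, or to an arbitrary single input if this set is empty. This gives pairs $(A_{ij},B_{ij})$. The pairs $(A_i\cap A_{ij},B_i\cap B_{ij})$, indexed by the concatenation of all the tuples, form a cover with the averaged exponents.

The wall of a Boolean combination lies in the union of the walls, so the union of the covers proves the second claim. ∎

### 4.2 Construction of the Data Structure

Suppose that $\Pi$ has $(\theta,\sigma)$-covers with $\sigma\ge1$. Fix a large constant $r$ and use the covers with parameter $2r$.

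**The tree.** Each node $v$ has a set $Y_v\subseteq Y$, and the root has $Y$. If $|Y_v|<2rh$, then $v$ is a leaf. Otherwise we compute a cover for $Y_v$. Each of its pairs becomes a child $u$, labeled $(A_u,B_u)$, with $Y_u=Y_v\cap B_u$. By (C3), $|Y_u|\le|Y_v|/r$, so the depth is at most $\log_rn$.

**Classes.** For an internal node $v$, consider the sets $B_u$ for all children $u$ of $v$ and of its ancestors. There are $O(\log n)$ of them. Fact 4 gives a decomposition of $\mathbb R^t$ into $\log^{O(1)}n$ connected cells that respects these sets. We group $Y_v$ by cell and store each nonempty group as a list, together with its size. We call these lists *classes*. At a leaf, each point is a class of its own.

**Routes.** The products in a cover may overlap, so we assign each pair $(x,y)$ to a single node. The *route* of the pair starts at the root and repeatedly moves to the first child $u$ with $(x,y)\in A_u\times B_u$. It ends when there is no such child. A route can be computed in $O(\log n)$ time.

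**Queries.** A query $x$ visits the root and, recursively, every child $u$ with $x\in A_u$. At each visited node $v$, it takes one representative $y$ from each class. It outputs the class if the route of $(x,y)$ ends at $v$ and $(x,y)\in\Pi$.

**Correctness.** For each $y\in Y$, the route of $(x,y)$ ends at exactly one node $v$. This node is visited, and $y\in Y_v$. It remains to show that, at an internal node $v$, the outcome of the test does not depend on the representative.

Let $\psi$ be the cell of a class at $v$. All points of $\psi$ make the same choice at $v$ and at each of its ancestors. So either all their routes end at $v$ or none does. If they all do, then $\{x\}\times\psi$ misses $A_u\times B_u$ for every child $u$ of $v$. By (C1) it misses $W$. Since $\psi$ is connected, the generic value is constant on $\{x\}\times\psi$. There are no ties, so $\Pi$ is constant on the class. Hence the output classes are disjoint, and their union is the answer.

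**Cost.** There is a constant $C'$, independent of $r$, such that depth $i$ has at most $(C'r^\sigma)^i$ nodes, of which a query visits at most $(C'r^\theta)^i$. Each of these nodes holds at most $n/r^i$ points. Up to polylogarithmic factors, the space and expected preprocessing time are therefore $n^{\sigma+\log_rC'}$, and the query time is $n^{\theta+\log_rC'}$. We choose $r$ so that $\log_rC'<\varepsilon$.

### 4.3 Degenerate Inputs

We use symbolic perturbation [16, 27]. Number all coordinates, with those of the query last, and add $\xi_i$ to the $i$-th one, where $1\gg\xi_1\gg\xi_2\gg\cdots>0$ are infinitesimals. A local test becomes a polynomial of bounded degree in $O(1)$ infinitesimals. Its sign is that of its dominant term, which is found in $O(1)$ time.

For a fixed input and query, only finitely many tests are possible. We can therefore choose real values $\xi_1,\xi_2,\dots$ in turn, as small as we like, that reproduce all the symbolic signs and make the instance generic. The symbolic execution is an execution on that instance. A small enough perturbation does not change the answer for any pair that is not a tie. This proves the following.

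**Proposition 9.** If $\Pi$ has $(\theta,\sigma)$-covers with $\sigma\ge1$, then it has a data structure with $O^*(n^\sigma)$ space and expected preprocessing time, and $O^*(n^\theta)$ query time. A query returns a disjoint union of stored lists, which is correct on all inputs except possibly ties.

The same argument allows the given coordinates to be Laurent polynomials of bounded degree in two further infinitesimals $\eta_1\gg\eta_2\gg\xi_1$. We will use these to eliminate ties.

### 4.4 Using the Framework

**Theorem 10.** Let $\Pi\subseteq\mathbb R^s\times\mathbb R^t$ have rank $\rho$. Then the conclusion of Proposition 9 holds for every $(\theta,\sigma)$ in the convex hull of
$$(0,s),\qquad\Big(1-\frac1\rho,\ 2-\frac1\rho\Big),\qquad\Big(1-\frac1t,\ 1\Big).$$

*Proof.* Lemmas 5 and 7 give covers for the middle point. The projections of $W^*$ to $\mathbb R^s$ and $\mathbb R^t$ are witnesses of types $(s,0,s-1)$ and $(t,t-1,0)$, and they give the two classical endpoints. Apply Lemma 8 and Proposition 9. ∎

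**Theorem 11.** Any $n$ semialgebraic sets of constant complexity in $\mathbb R^d$ can be preprocessed in $O^*(n^{2-1/d})$ space and expected time so that the sets meeting a query set of constant complexity can be counted in $O^*(n^{1-1/d})$ time, and reported in $O(k)$ additional time. The answers are exact for all inputs and queries.

*Proof.* After padding, there is a constant $m$ such that every object is a union of $m$ basic sets
$$\{c\in\mathbb R^d: f_i(c)\ge0,\ g_i(c)>0\text{ for }1\le i\le m\}$$
of degree at most $m$. Replace each basic set by
$$\{c:\ |c|^2\le1/\eta_1,\ \ f_i(c)+\eta_2\ge0,\ \ g_i(c)-\eta_1\ge0\text{ for }1\le i\le m\}.$$
The new set belongs to the family of sets cut out of a ball by $2m$ weak inequalities of degree at most $m$. We parametrize this family by the squared radius and all the coefficients. Its intersection predicate is closed, by compactness, so it has rank at most $d$ by Lemma 3. Intersection of two modified objects is a disjunction of $m^2$ such predicates. By Lemmas 5, 7 and 8, it has $(1-1/d,2-1/d)$-covers.

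It remains to check that the replacement preserves the answers and leaves no ties. Suppose two original basic sets share a point. For small $\eta_1$ and any $\eta_2>0$, this point satisfies all the modified inequalities strictly. So the modified sets meet, and they continue to meet under small perturbations.

Suppose instead that the two basic sets are disjoint, and fix $\eta_1>0$. The minimum of all the functions $f_i$ and $g_i-\eta_1$, over both sets, is negative everywhere. It is bounded away from zero on the compact ball $|c|^2\le2/\eta_1$. For small $\eta_2$ the modified sets are therefore disjoint, and they remain so under small perturbations. Proposition 9 completes the proof. ∎

Running $n$ queries counts the intersecting pairs between two collections of $n$ objects in $O^*(n^{2-1/d})$ expected time. Pairing each stored list with the queries that output it also partitions the edges of their intersection graph into complete bipartite graphs, with $O^*(n^{2-1/d})$ vertices in total.

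Polytopes have smaller witnesses, and for them the framework is optimal.

**Theorem 12.** If the inputs and queries are convex hulls of $O(1)$ points in $\mathbb R^d$, where $d\ge2$, then Theorem 11 holds with $O^*(n^{2d/(d+1)})$ space and expected preprocessing time, and $O^*(n^{(d-1)/(d+1)})$ query time.

*Proof.* Replace each vertex $v$ by the $2d$ points $v\pm\eta_1e_i$. Intersecting polytopes now share an interior point, and disjoint ones remain at positive distance. So the answers are preserved and there are no ties.

By Kirchberger's theorem, two hulls meet exactly when this is already so for some $d+2$ of the points. The Radon partition of $d+2$ points in general position is determined by their orientations (see [22] for both facts). So, up to a nowhere dense set, which does not affect the wall, the predicate is a Boolean combination of orientation predicates. Each involves $a$ query points and $b$ input points, where $a+b=d+1$. By Lemma 8 it suffices to treat one of them. If $a=0$ or $b=0$, then $W^*$ is empty and Lemma 7 applies trivially.

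Otherwise, the wall consists of the configurations that lie in a hyperplane. Let $M$ be its dense subset on which the points span a non-vertical hyperplane, any $d$ of them are affinely independent, and the affine hulls of the two groups meet in one point.

This point is a witness of type $(d,a-1,b-1)$. The hyperplane, given by its $d$ coefficients, is a witness of type $(d,b-1,a-1)$. Both maps are open, because small translations and vertical shears preserve $M$ and move the witness to any nearby value. Lemma 7 gives covers for $(1-1/a,\,d/a)$ and $(1-1/b,\,d/b)$. Since $2/(d+1)$ lies between $1/a$ and $1/b$, Lemma 8 gives covers for $\big(\frac{d-1}{d+1},\frac{2d}{d+1}\big)$. Apply Proposition 9. ∎

These bounds satisfy $S(n)Q(n)^d=O^*(n^d)$. Simplex range reporting is a special case, so they are optimal in the pointer machine model up to the factors $n^\varepsilon$ [15].

## 5 A Lower Bound for Every Predicate

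One-sided reporting can be unusually easy, as it is for halfplanes. We therefore consider *difference queries*: given $x$ and $x'$, report the inputs $y$ for which exactly one of $(x,y)$ and $(x',y)$ is in $\Pi$. By Lemma 8, the bounds of Theorem 10 hold for these queries too. The following argument is valid however ties are answered.

### 5.1 Construction of Input Points and Queries

Let $\rho\ge2$, and move the origin to a regular point where $\beta_w$ has rank $\rho-1$. Choose $\rho-1$ vectors in each of $\phi_x^\perp$ and $\phi_y^\perp$ on which $\beta_w$ is nonsingular. Add one transversal vector on each side, listed first, and restrict $x$ and $y$ to the two spans. We may then assume that $x,y\in\mathbb R^\rho$ and $\phi_{x_1}(0)>0$.

Put $g=(\phi_{x_2},\dots,\phi_{x_\rho})/\phi_{x_1}$. The Jacobian of $y\mapsto(\phi,g)$ at the origin is block triangular and nonsingular. By the inverse function theorem, there are small closed cubes $U,V$ centered at the origin with these properties:

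- On a neighborhood of $U\times V$ we have $\phi_{x_1}=\Theta(1)$, and the sign of $\phi$ determines $\Pi$ wherever $\phi\neq0$.
- For each $x\in U$, the map $y\mapsto(\phi,g)$ is injective on $V$, has Jacobian determinant of magnitude $\Theta(1)$, and covers a fixed ball around the origin.

Let $\delta>0$ be small. For $x\in U$ we use the query $(x,x+c\delta e_1)$, where $c$ is a small constant. Every output $y\in V$ satisfies $|\phi(x,y)|\le\delta$. For some constant $c'>0$, every input with $-c'\delta<\phi(x,y)<0$ is an output, and this region has volume $\Omega(\delta)$.

The next two lemmas are proved in the appendices.

**Lemma 13.** If $A\subseteq U$ and $B\subseteq V$ are compact and $|\phi|\le\delta$ on $A\times B$, then $\operatorname{Vol}(A)\operatorname{Vol}(B)=O(\delta^{\rho+1})$.

For $T\subset V$, let $A(T)=\{x\in U:|\phi(x,y)|\le\delta\text{ for all }y\in T\}$. Put $\ell=\lceil\sqrt{\log n}\rceil$.

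**Lemma 14.** If $n$ is large and $n\delta\ge\ell$, then there is a set $Y\subset V$ of $n$ points such that:

(a) the queries in a subset of $U$ of volume $\Omega(1)$ have $\Omega(n\delta)$ outputs;

(b) $\operatorname{Vol}(A(T))\le2^{O(\ell)}n\delta^{\rho+1}$ for every $\ell$-element subset $T\subseteq Y$.

### 5.2 The Counting Argument

Consider a structure for $Y$ with $S$ nodes and query time $Q+O(k)$. Set $\delta=C(Q+\ell)/n$, with $C$ so large that the queries in (a) have $k\ge Q+2\ell$ outputs. We may assume that $\delta$ is small, since otherwise the bound below is trivial.

Such a query explores $O(k)$ nodes. Take a spanning out-tree of these nodes and mark one copy of each output. Repeatedly remove a lowest subtree with at least $\ell$ marks. Each removed piece has fewer than $2\ell$ marks, so there are $\Omega(k/\ell)$ disjoint pieces. At least half of them have $O(\ell)$ nodes.

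Let $\mathcal T$ be the collection of $\ell$-element subsets of $Y$ that are stored within some out-tree of this size. Since out-degrees are at most two, $|\mathcal T|\le 2^{O(\ell)}S$. Each query $x$ in (a) lies in $A(T)$ for $\Omega(n\delta/\ell)$ sets $T\in\mathcal T$. Integrating over $x$ and using (b) gives
$$\Omega(n\delta/\ell)\le\sum_{T\in\mathcal T}\operatorname{Vol}(A(T))\le2^{O(\ell)}S\,n\delta^{\rho+1}.$$
Hence $S\ge2^{-O(\ell)}\delta^{-\rho}$. We have proved the following theorem, which is trivial for $\rho=1$.

**Theorem 15.** For every predicate of rank $\rho$, a pointer machine structure that answers difference queries in $Q(n)+O(k)$ time satisfies
$$S(n)\ge\big(n/Q(n)\big)^{\rho}\,2^{-O(\sqrt{\log n})}.$$
In particular, its balanced cost is at least $n^{2-2/(\rho+1)-o(1)}$.

## 6 Conclusion and Open Problems

In terms of balanced cost, difference queries for a predicate of rank $\rho$ lie between simplex range searching in dimension $\rho$ and in dimension $2\rho-1$. Intersection searching in $\mathbb R^d$ reduces to predicates of rank at most $d$, however complicated the objects are.

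The main open problem is whether the exponent $2-2/(\rho+1)$ is always attainable. For $\rho=2$ this is closely related to cutting curves into pseudo-segments, where Chan and Zheng [13] recently improved the exponent $3/2$ to $13/9$ for circles and parabolas. A second question is whether every query time $n^\theta$, with $\theta>0$, can be achieved with a space exponent that depends only on $\theta$ and $d$. The lower bounds of [3] rule this out for query time $n^{o(1)}$.

## References

1. H. Abelson. Lower bounds on information transfer in distributed computations. *J. ACM* 27, 1980.
2. P. Afshani. Improved pointer machine and I/O lower bounds for simplex range reporting and related problems. *SoCG* 2012.
3. P. Afshani and P. Cheng. On semialgebraic range reporting. *SoCG* 2022.
4. P. Afshani and P. Cheng. Lower bounds for intersection reporting among flat objects. arXiv:2302.11433.
5. P. K. Agarwal, B. Aronov, E. Ezra, M. J. Katz and M. Sharir. Intersection queries for flat semi-algebraic objects in three dimensions and related problems. arXiv:2203.10241.
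6. P. K. Agarwal, B. Aronov, E. Ezra and J. Zahl. Efficient algorithm for generalized polynomial partitioning and its applications. *SIAM J. Comput.* 50, 2021.
7. B. Aronov and M. Sharir. Almost tight bounds for eliminating depth cycles in three dimensions. *Discrete Comput. Geom.* 59, 2018.
8. S. Barone and S. Basu. Refined bounds on the number of connected components of sign conditions on a variety. *Discrete Comput. Geom.* 47, 2012.
9. S. Basu, R. Pollack and M.-F. Roy. *Algorithms in Real Algebraic Geometry*. Springer, 2006.
10. J. Bochnak, M. Coste and M.-F. Roy. *Real Algebraic Geometry*. Springer, 1998.
11. R. Bryant, S. S. Chern, R. Gardner, H. Goldschmidt and P. Griffiths. *Exterior Differential Systems*. Springer, 1991.
12. T. M. Chan, P. Cheng and D. W. Zheng. Semialgebraic range stabbing, ray shooting, and intersection counting in the plane. *SoCG* 2024.
13. T. M. Chan and D. W. Zheng. Cutting circles and parabolas into fewer pseudosegments. arXiv:2612.08300.
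14. B. Chazelle. Lower bounds for orthogonal range searching: I. The reporting case. *J. ACM* 37, 1990.
15. B. Chazelle and B. Rosenberg. Simplex range reporting on a pointer machine. *Comput. Geom.* 5, 1996.
16. H. Edelsbrunner and E. P. Mücke. Simulation of simplicity. *ACM Trans. Graph.* 9, 1990.
17. J. Ellenberg, J. Solymosi and J. Zahl. New bounds on curve tangencies and orthogonalities. *Discrete Analysis*, 2016.
18. E. Ezra and M. Sharir. On ray shooting for triangles in 3-space and related problems. arXiv:2102.07310.
19. E. Ezra and M. Sharir. Intersection searching amid tetrahedra in four dimensions. arXiv:2208.06703.
20. P. T. Gressman. Geometric averaging operators and nonconcentration inequalities. *Anal. PDE* 15, 2022.
21. L. Guth. Polynomial partitioning for a set of varieties. *Math. Proc. Cambridge Philos. Soc.* 159, 2015.
22. J. Matoušek. *Lectures on Discrete Geometry*. Springer, 2002.
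23. J. Matoušek. Range searching with efficient hierarchical cuttings. *Discrete Comput. Geom.* 10, 1993.
24. D. H. Phong and E. M. Stein. Hilbert integrals, singular integrals, and Radon transforms I. *Acta Math.* 157, 1986.
25. M. Sharir and J. Zahl. Cutting algebraic curves into pseudo-segments and applications. *J. Combin. Theory Ser. A* 150, 2017.
26. V. N. Vapnik and A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.* 16, 1971.
27. C.-K. Yap. Symbolic treatment of geometric degeneracies. *J. Symbolic Comput.* 10, 1990.

## Appendix A: Proof of Lemma 13

Assume $\operatorname{Vol}(B)>0$. For $y_1,\dots,y_\rho\in B$, the polynomial map $x\mapsto(\phi(x,y_i))_{i\le\rho}$ sends $A$ into $[-\delta,\delta]^\rho$. Let $J$ be the absolute value of its Jacobian determinant. By Bézout's theorem, each value has $O(1)$ preimages with $J\ne0$. The change of variables formula gives
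$$\int_AJ\,dx=O(\delta^\rho).\tag{3}$$

Now fix $x\in A$ and draw the $y_i$ independently and uniformly from $B$. Up to constant factors, $J$ is the volume of the simplex with vertices $g_i=g(x,y_i)\in\mathbb R^{\rho-1}$. Let $\mu$ be the expected volume of this simplex. Since $(\phi,g)$ are coordinates on $V$ and $|\phi|\le\delta$ on $B$, each $g_i$ has density $O(\delta/\operatorname{Vol}(B))$.

Draw one more point $g_0$. By Markov's inequality, with probability at least $1/2$, all $\rho+1$ simplices obtained by omitting one point have volume at most $2(\rho+1)\mu$. By symmetry, with probability at least $1/(2\rho+2)$, this holds and the simplex omitting $g_0$ is a largest one. In that event, the barycentric coordinates of $g_0$ with respect to the other points lie in $[-1,1]$. So $g_0$ lies in a region of volume $O(\mu)$ determined by the other points.

It follows that $\mu\delta/\operatorname{Vol}(B)=\Omega(1)$. Hence $\mathbb E J=\Omega(\operatorname{Vol}(B)/\delta)$ for every $x\in A$. Taking expectations in (3) proves the lemma. ∎

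## Appendix B: Proof of Lemma 14

Draw $n$ points independently and uniformly from $V$. Each query has $\Omega(n\delta)$ outputs with probability $1-o(1)$, by Chebyshev's inequality. By Fubini's theorem and Markov's inequality, (a) holds with probability $1-o(1)$.

For (b), let $\Psi(y)\in\mathbb R^m$ be the vector of monomials of degree at most $\deg\phi$. Then $m=O(1)$, and $\phi(x,y)$ is linear in $\Psi(y)$. Given $T$, choose $T_0\subseteq T$ so that $\Psi(T_0)$ is a basis of the span of $\Psi(T)$ with maximum volume. By Cramer's rule, every vector in $\Psi(T)$ is a combination of $\Psi(T_0)$ with coefficients in $[-1,1]$. Therefore $T$ lies in
$$B(T_0)=\{y\in V:|\phi(x,y)|\le m\delta\text{ for all }x\in A(T_0)\}.$$

Put $\nu=n^{-1-(m+1)/(\ell-m)}=2^{-O(\ell)}/n$. Condition on any nonempty set $T_0$ of at most $m$ sample points. If $\operatorname{Vol}(B(T_0))\le\nu\operatorname{Vol}(V)$, then the probability that $B(T_0)$ contains $\ell-m$ further sample points is at most $(n\nu)^{\ell-m}=n^{-m-1}$. There are at most $n^m$ choices of $T_0$. So, with probability at least $1-1/n$, every $\ell$-element set $T$ has $\operatorname{Vol}(B(T_0))>\nu\operatorname{Vol}(V)$.

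Apply Lemma 13 to $A(T_0)\times B(T_0)$, with $m\delta$ in place of $\delta$. Since $A(T)\subseteq A(T_0)$, this gives (b). ∎
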